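\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[totalwidth=17cm,totalheight=24cm]{geometry}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[equation]{Definition}
\newtheorem{rem}[equation]{Remark}

\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\E{{\mathbb E}}
\def\g{{\mathfrak g}}
\def\cC{{\mathcal C}}
\def\cD{{\mathcal D}}
\def\cH{{\mathcal H}}
\def\cN{{\mathcal N}}
\def\cP{{\mathcal P}}
\def\cQ{{\mathcal Q}}
\def\cW{{\mathcal W}}
\def\Ga{\Gamma}
\def\La{\Lambda}
\def\De{\Delta}
\def\al{\alpha}
\def\de{\delta}
\def\la{\lambda}
\def\eps{\epsilon}
\def\Ad{\operatorname{Ad}}
\def\rk{\operatorname{rk}}

\title{Locally quasiconvex groups in uniform lattices:\\ A virtual perturbation theorem}
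\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We prove that every homomorphism from a cubulated, locally quasiconvex hyperbolic group to a complex Lie group can be perturbed, on a subgroup of finite index, into any prescribed uniform lattice. For free groups this is a theorem of Bowen. As an application, if such a group is an Anosov subgroup of a complex simple Lie group $G$, then it is virtually isomorphic to a thin Anosov subgroup of every uniform lattice in $G$. The proof solves a finite system of gluing equations by convex duality, using square-summable infinitesimal deformations.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $\Ga$ be a uniform lattice in a Lie group $G$. In \cite{Bowen}, Bowen posed the problem of finding subgroups of $\Ga$ by slightly changing given subgroups of $G$, and made it precise as follows. Fix a left-invariant Riemannian metric $d$ on $G$, a group $\La$ with a finite symmetric generating set $\Sigma$, and a homomorphism $\rho:\La\to G$. A map $f:\La\to G$ is an {\em $\eps$-perturbation} of $\rho$ if
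$$
d\bigl(f(\la a),f(\la)\rho(a)\bigr)\le\eps\qquad(\la\in\La,\ a\in\Sigma).
$$
It is {\em virtually a homomorphism into $\Ga$} if there is a finite index subgroup $\La'<\La$ such that $f(\La')\subset\Ga$ and $f(\la'\la)=f(\la')f(\la)$ for all $\la'\in\La'$, $\la\in\La$. Bowen proved that such perturbations exist for every $\eps>0$ when $\La$ is free. He left the problem open for groups with relations, beginning with surface groups.

We solve this problem for complex Lie groups $G$ and a large class of groups $\La$. A word hyperbolic group is {\em locally quasiconvex} if all its finitely generated subgroups are quasiconvex, and {\em cubulated} if it acts properly and cocompactly on a $CAT(0)$ cube complex.

\begin{thm}[Virtual perturbation theorem]\label{thm:main}
Let $\La$ be a cubulated, locally quasiconvex hyperbolic group, $G$ a connected complex Lie group and $\Ga<G$ a uniform lattice. Then for every homomorphism $\rho:\La\to G$ and every $\eps>0$ there is an $\eps$-perturbation of $\rho$ which is virtually a homomorphism into $\Ga$.
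\end{thm}

Nothing is assumed about $\rho$. It need not be discrete, faithful or irreducible, and it may be a singular point of the representation variety. The theorem applies to one-relator groups with torsion or with negative immersions \cite{Wise,Linton1,Linton2}, to hyperbolic limit groups \cite{Dahmani,Wise}, and to convex cocompact Kleinian groups of infinite covolume \cite{Morgan,Wise}. Local quasiconvexity cannot be dropped, see Remark~\ref{rem:mostow}. The complex structure is used at one point, in \eqref{eq:mean}. We make no claim for general real Lie groups or for nonuniform lattices.

\medskip
We derive the following consequences in Section~\ref{sec:appl}.

1. A subgroup of a lattice $\Ga<G$ is {\em thin} if it is Zariski dense in $G$ and has infinite index in $\Ga$. Within our class of groups, the commensurability types of thin Anosov subgroups of $\Ga$ depend only on $G$:

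\begin{thm}[Thin Anosov subgroups]\label{thm:thin}
Let $G$ be a connected complex simple Lie group and $\La$ a nonelementary, cubulated, locally quasiconvex hyperbolic group with an Anosov representation $\La\to G$. Then every uniform lattice in $G$ contains a thin subgroup which is Anosov with respect to the same parabolic subgroup and is isomorphic to a finite index subgroup of $\La$.
\end{thm}

2. In particular, every higher rank uniform lattice in a complex simple group has thin subgroups which do not split over finite or cyclic groups:

\begin{cor}[Carpet subgroups]\label{cor:carpet}
Every uniform lattice in a connected complex simple Lie group of rank $\ge2$ contains a thin Borel Anosov subgroup whose boundary is a Sierpi\'nski carpet.
\end{cor}

This includes the lattices in $SL(3,\C)$ defined by division algebras of degree three. Their $\Q$-groups have no proper nontrivial semisimple $\Q$-subgroups, so one cannot start by bending a smaller lattice.

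3. In large dimensions every group in our class occurs:

\begin{cor}[Universality]\label{cor:univ}
Let $\La$ be a nonelementary, cubulated, locally quasiconvex hyperbolic group, for instance a one-relator group with torsion and at least two generators. For $n\ge n(\La)$, every uniform lattice in $SL(n,\C)$ contains a thin Anosov subgroup isomorphic to a finite index subgroup of $\La$.
\end{cor}

Our results and methods are related to earlier work as follows.

\medskip
(a) Apart from \cite{Bowen}, the closest results concern special representations of surface groups. Kahn and Markovi\'c \cite{KM1} constructed nearly Fuchsian surface subgroups in all uniform lattices of $PSL(2,\C)$. Kahn, Labourie and Mozes \cite{KLM} extended this to a class of semisimple groups containing the complex ones. Rao \cite{Rao} showed that a quasi-Fuchsian group of genus two is virtually conjugate into any cocompact Kleinian group by a map of small dilatation, and asked about higher genus and higher rank. These proofs glue pairs of pants along closed geodesics. We glue along nonabelian free groups, and the proof of Theorem~\ref{thm:main} uses no mixing.

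\medskip
(b) The passage from weights to finite actions of free groups is Bowen's. The scheme of solving gluing equations and then matching the pieces in a finite cover follows Agol \cite{Agol}. Kahn and Markovi\'c \cite{KM2} corrected approximate solutions of their gluing equations by means of good pants homology. We make the correction on the dual side, using mixed differences in the spirit of Hoeffding's decomposition \cite{Hoeffding} and of linearity testing \cite{BLR}.

\medskip
(c) The main algebraic inputs are the virtual free-by-cyclic structure of $\La$ \cite{KL,FLS}, Jaikin-Zapirain's theorem on $L^2$-closed subgroups of free groups \cite{Jaikin}, and Wise's theorem on quasiconvex hierarchies \cite{Wise}. The Anosov property of the perturbations follows from the local-to-global principle of Kapovich, Leeb and Porti \cite{KLP2}.

\medskip
{\bf Organization of the paper.}
Section~\ref{sec:prelim} restates the problem in terms of finite actions. In Section~\ref{sec:split} we construct a splitting over a free group whose walls can be displaced independently. In Section~\ref{sec:main} we solve the gluing equations for this splitting and prove Theorem~\ref{thm:main}. Section~\ref{sec:appl} contains the applications.

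\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and conventions}

\begin{itemize}
\item $G$ is a connected complex Lie group with Lie algebra $\g$. The metric $d$ comes from a Hermitian norm $|\cdot|$ on $\g$, and $B(s)$ is the $s$-ball about $1\in G$.
\item $M=\Ga\backslash G$ carries the quotient metric, the right action of $G$ and the invariant probability measure $\nu$. Each right translation is Lipschitz. We write $D$ for the real dimension of $M$.
\item Partitions of $M$ are finite, and their cells are Borel sets of positive measure. Null sets are ignored. A {\em random point} of $M$ has law $\nu$, and $\E$ denotes expectation.
\item Groups act on finite sets from the right.
\end{itemize}

\subsection{Finite models}

\begin{dfn}[Finite model]
An {\em $\eps$-model} of $\rho:\La\to G$ is a finite $\La$-set $\Omega$ together with a map $x:\Omega\to M$ with $\eps$-dense image, such that
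$$
d\bigl(x(\omega a),x(\omega)\rho(a)\bigr)\le\eps\qquad(\omega\in\Omega,\ a\in\Sigma).
$$
We call $\rho$ {\em approximable} if it has $\eps$-models for all $\eps>0$.
\end{dfn}

Approximability does not depend on $\Sigma$ and passes to finitely generated subgroups. It also passes from a finite index subgroup $\La_1$ to $\La$. Indeed, induce the $\La_1$-set $\Omega$ up to $\La$ and put $x(\omega,r)=x(\omega)\rho(r)$, where $r$ runs through right coset representatives.

\begin{lem}[Models give perturbations]\label{lem:cocycle}
Let $\La$ be finitely presented and $(\Omega,x)$ an $\eps$-model with $\eps$ small. Then there is a map $\al:\Omega\times\La\to G$ with
$$
\al(\omega,\la\la')=\al(\omega,\la)\al(\omega\la,\la'),\qquad x(\omega)\al(\omega,\la)=x(\omega\la),
$$
such that each $\al(\omega,\cdot)$ is an $\eps$-perturbation of $\rho$. Consequently, an approximable $\rho$ satisfies the conclusion of Theorem~\ref{thm:main}.
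\end{lem}

\begin{proof}
Since $M$ is compact, the maps $g\mapsto yg$, $y\in M$, are injective on a fixed ball about $1$. For $a\in\Sigma$ let $\al(\omega,a)$ be the unique element $\eps$-close to $\rho(a)$ which takes $x(\omega)$ to $x(\omega a)$. Extend $\al$ to words by the cocycle rule. On each of finitely many defining relators, including the words $aa^{-1}$, the value is close to $1$ and fixes $x(\omega)$, so it equals $1$. Hence $\al$ descends to $\La$.

Changing $x$ at one point $\omega_0$, and $\eps$ by a bounded factor, we may assume that $x(\omega_0)$ is the trivial coset. Then $f=\al(\omega_0,\cdot)$ is virtually a homomorphism into $\Ga$, with $\La'$ the stabilizer of $\omega_0$.
\end{proof}

\subsection{Discretizing actions of free groups}\label{sec:free}

We need a measured version of Bowen's construction \cite[\S2]{Bowen}. Let $A$ be a free group with a fixed finite basis, $\rho:A\to G$ a homomorphism and $\cC$ a partition of $M$.

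A {\em $\cC$-graph} is a finite directed graph with edges labelled by basis elements and with a colouring $c$ of its vertices by cells of $\cC$, subject to two conditions. First, at most one edge with a given label begins, and at most one ends, at each vertex. Second, $\nu\bigl(c(z)\rho(a)\cap c(z')\bigr)>0$ for every $a$-edge from $z$ to $z'$. The graph is {\em complete} if the first condition holds with ``exactly one''. In this case its vertex set is an $A$-set.

\begin{lem}[Completion]\label{lem:complete}
Every $\cC$-graph embeds in a complete $\cC$-graph $Z$ which carries an $A$-invariant probability measure of full support giving mass $\nu(Q)$ to each colour $Q$.
\end{lem}

\begin{proof}
The numbers $n(Q)=\nu(Q)$ and $n_a(Q,Q')=\nu(Q\rho(a)\cap Q')$ solve the equations
$$
n(Q)=\sum_{Q'}n_a(Q,Q')=\sum_{Q'}n_a(Q',Q).
$$
The nonnegative solutions with the same support form an open cone in a rational subspace. So our solution is a positive combination $\sum t_jn^j$ of integer points of this cone. Each $n^j$ counts the vertices and edges of some complete $\cC$-graph $Z_j$. After replacing $n^1$ by a large multiple and rescaling $t_1$, we can choose $Z_1$ to contain the given graph. Let $Z$ be the disjoint union of the $Z_j$, and give the vertices of $Z_j$ mass $t_j$.
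\end{proof}

Given such a $Z$, cut each cell $Q$ into sets $M_z$, $c(z)=Q$, of the prescribed masses, and identify each $M_z$ with an interval of that length. This defines a measure preserving right action $*$ of $A$ on $M$ with $M_z*w=M_{zw}$.

Now let $\cP$ be a partition and $W\subset A$ a set of words of length $\le\ell$. Let $\cP_j$ be the common refinement of the partitions $\cP\rho(w)$, $|w|\le j$, and take $\cC=\cP_\ell$. For a basis element or inverse basis element $a$, the points $y*a$ and $y\rho(a)$ lie in the same cell of $\cP_{\ell-1}$. By induction, $y*w$ and $y\rho(w)$ lie in the same cell of $\cP_{\ell-|w|}$. Thus
\begin{equation}\label{eq:samecell}
y*w\ \text{ and }\ y\rho(w)\ \text{ lie in the same cell of $\cP$ for all $w\in W$.}
\end{equation}
We call $Z$, with these data, a {\em $(\cP,W)$-discretization}. In particular, homomorphisms of finitely generated virtually free groups are approximable. This settles Theorem~\ref{thm:main} for elementary $\La$.

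\section{Sparse splittings}\label{sec:split}

In this section we reduce the problem to HNN extensions of free groups in which the two associated subgroups are far apart. We then show that the walls of such a splitting admit many square-summable displacements.

\subsection{Existence of sparse splittings}

\begin{dfn}[Sparse splitting]\label{dfn:sparse}
Let $\De=\langle P,t\mid tAt^{-1}=B\rangle$ be an HNN extension of a finitely generated free group $P$ along nontrivial free factors $A$ and $B$. We call it {\em sparse} if:

(i) $A\cap gBg^{-1}=1$ for all $g\in P$.

(ii) Every subgroup of $P$ containing $A$ and a $P$-conjugate of $B$ has rank $\ge2\rk A$.
\end{dfn}

\begin{prop}\label{prop:sparse}
Let $\La$ be a nonelementary, cubulated, locally quasiconvex hyperbolic group. Then a torsion-free finite index subgroup $\La_1<\La$ is a retract of a sparse HNN extension $\De$. Moreover, $\La_1$ contains two members of a basis of $A$.
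\end{prop}

\begin{proof}
1. By \cite{Agol}, $\La$ is virtually compact special. Virtually compact special, locally quasiconvex hyperbolic groups are virtually free-by-cyclic \cite[Appendix A]{FLS}. So we may assume that $\La=N\rtimes\langle t\rangle$, where $t$ has infinite order and $N$ is nonabelian free, possibly of infinite rank. Let $\phi$ denote the exponent sum of $t$.

Choose a finite set $X\subset N$ which generates $\La$ together with $t$ and contains two members of a basis of $N$. For some $\ell\ge1$, a finite set of defining relators consists of words in the sets $t^iXt^{-i}$, $0\le i\le\ell$. Then $\La$ is the HNN extension of $\langle A_0,tA_0t^{-1}\rangle$ along $A_0=\langle t^iXt^{-i}:0\le i<\ell\rangle$, as in \cite{BS}. Let $A\supset A_0$ be generated by a finite part of the basis of $N$, and put $n=\rk A$. Let $\De_1$ be the abstract HNN extension of $P_1=\langle A,tAt^{-1}\rangle$ along the free factors $A$ and $tAt^{-1}$. The natural maps $\La\to\De_1\to\La$ compose to the identity.

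Since $A$ is quasiconvex in $\La$, the elements $g\in\La$ with $A\cap gAg^{-1}\ne1$ lie in finitely many double cosets of $A$, see \cite{GMRS}. So there is $k\ge1$ such that
\begin{equation}\label{eq:height}
A\cap gAg^{-1}=1\quad\text{whenever }|\phi(g)|\ge k .
\end{equation}
The same holds in $\De_1$, because the retraction preserves $\phi$ and is injective on $A$.

Give the edge $gA$ of the Bass--Serre tree of $\De_1$ the height $\phi(g)$. Every vertex then has lower and upper edges, at two consecutive heights. Put $m=2nk$, $\De=\phi^{-1}(m\Z)<\De_1$ and $\La_1=\La\cap\De$. Then $\La_1$ is a retract of $\De$. Cutting the tree at the midpoints of the edges with heights in $m\Z$ exhibits $\De$ as an HNN extension with stable letter $t^m$, associated subgroups $A$ and $B=t^mAt^{-m}$, and base
$$
P=P_1*_{tAt^{-1}}tP_1t^{-1}*_{t^2At^{-2}}\cdots\,t^{m-1}P_1t^{1-m}.
$$
Each amalgamated subgroup is a free factor on both sides. Hence $P$ is free, and $A$ and $B$ are free factors of it. Property (i) follows from \eqref{eq:height}.

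\medskip
2. We prove (ii) by an accessibility count, compare \cite{Weidmann}. Suppose that $L<P$ contains $A$ and $gBg^{-1}$, with $g\in P$, and that $\rk L<2n$. In the piece of the cut tree stabilized by $P$, these two subgroups are the stabilizers of half-edges at heights $0$ and $m$. Consider the subtree spanned by the $L$-orbits of these half-edges. Its quotient by $L$ is a finite graph of groups with two half-edges. Its vertex and edge groups have finite rank by Howson's theorem.

For a vertex $v$ of the quotient, let $r_v$ be the rank of its group and $d_v$ its valence. Let $r_v^-$ and $r_v^+$ be the sums of the ranks of its lower and upper edge groups. Half-edges are included in all counts. By the Kurosh theorem, the free product of the lower edge groups is a free factor of the vertex group, and likewise for the upper ones. So $r_v^\pm\le r_v$. Put
$$
\de_v=(r_v-r_v^-)+(r_v-r_v^+)+(d_v-2).
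$$
If $d_v=1$, the edge group is a proper free factor, because every vertex of the subtree has valence $\ge2$. In this case $\de_v\ge1$. Hence $\de_v\ge0$ for all $v$. Moreover, if $\de_v=0$ and $r_v>0$, then $v$ has one lower and one upper edge, and both edge groups equal the vertex group. Computing the Euler characteristic of $L$ gives
$$
\sum_v\de_v=2(\rk L-1)-2(n-1)<2n .
$$
So there is $j$ with $0\le j\le m-k$ such that $\de_v=0$ for all vertices between the heights $j$ and $j+k$. A nontrivial edge group at height $j$ would then fix an edge at height $j+k$, contrary to \eqref{eq:height}. Thus $j>0$, and all edge groups at height $j$ are trivial. These edges separate the two half-edges. So $L$ has a free product decomposition in which $A$ and $gBg^{-1}$ are conjugate into different factors. Both are free factors of every subgroup of $P$ containing them. Hence $\rk L\ge2n$, a contradiction.
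\end{proof}

A homomorphism $\La_1\to G$ extends to $\De$ through the retraction. Theorem~\ref{thm:main} therefore follows from the next result.

\begin{thm}[Sparse splittings are approximable]\label{thm:approx}
If $\De$ is a sparse HNN extension, then every homomorphism $\rho:\De\to G$ is approximable.
\end{thm}

We fix $\De$, with stable letter $t$, and $\rho$ until the end of Section~\ref{sec:main}.

\subsection{Walls}\label{sec:walls}

Let $\Sigma$ now be a basis of $P$ together with the inverses, and consider the Cayley tree of $P$. The group $P$ acts from the right on $A\backslash\De$, and the cosets $A$ and $At^{-1}$ have the stabilizers $A$ and $B$. In the Schreier graphs of these two orbits choose finite connected full subgraphs which contain the base points and carry the fundamental groups. We require the first to contain all neighbours of its base point. Let $R\subset P\cup t^{-1}P$ be a set of coset representatives for their vertices, with $1,t^{-1}\in R$.

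A {\em wall} is a coset $gA$ with $g\in P\cup Pt$. The set $\cW$ of walls is the left $P$-set $P/A\sqcup P/B$. We say that the wall $gA$ {\em contains} the vertex $p\in P$ if $p\in gAR$. By the choice of $R$, the vertices of a wall span a subtree. The walls containing $p$ are the $pr^{-1}A$, so they are indexed by $r\in R$. Those containing the edge $[p,pa]$, $a\in\Sigma$, are indexed by
$$
R_a=\{r\in R: ra\in AR\}.
$$
Note that $1\in R_a$. For $r\in R_a$ we always write
\begin{equation}\label{eq:rw}
ra=wr',\qquad w=w(r,a)\in A,\quad r'\in R_{a^{-1}} .
\end{equation}
The wall with index $r$ at $p$ has index $r'$ at $pa$. Let $W\subset A$ be the finite set of all $w(r,a)$.

\begin{lem}[Bounded overlaps]\label{lem:overlap}
Two distinct walls share no segment of length $|R|^2$.
\end{lem}

\begin{proof}
Otherwise they have the same pair of indices at two distinct vertices $p,q$, and $qp^{-1}$ stabilizes both. This contradicts either the malnormality of free factors or Definition~\ref{dfn:sparse}(i).
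\end{proof}

\subsection{Square-summable displacements}

A {\em displacement} is a function $o:\cW\to\g$. Let $\cH$ be the space of displacements, modulo constants, for which
$$
\|o\|^2=\sum_{p\in P}\ \sum_{u,u'\ni p}\bigl|\Ad\rho(p)^{-1}\bigl(o(u)-o(u')\bigr)\bigr|^2<\infty .
$$
Since every edge lies in a wall, $\cH$ is a complex Hilbert space. The group $P$ acts on it unitarily by $(p\cdot o)(u)=\Ad\rho(p)\,o(p^{-1}u)$.

\begin{prop}[Walls move independently]\label{prop:flex}
Restriction to the walls containing $1$ maps $\cH$ onto $\g^R/\g$.
\end{prop}

We use the following facts about a finitely generated free group $F$ and $\Bbbk=\Q$ or $\C$. The division closure $\mathbb D_\Bbbk$ of $\Bbbk[F]$ in the ring of operators affiliated with the group von Neumann algebra is a division ring \cite{Linnell}. By \cite{Hughes} it embeds, over $\Bbbk[F]$, in the Malcev--Neumann ring $\Bbbk((F))$ of series with well-ordered support for a fixed bi-invariant order. A finitely generated $\C[F]$-submodule of a left $\mathbb D_\C$-vector space embeds in some $\ell^2(F)^k$. This follows by clearing denominators, since the ring of affiliated operators is the Ore localization of the von Neumann algebra; see \cite[\S2.4]{Jaikin}.

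\begin{thm}[{Jaikin-Zapirain \cite[Corollary 1.4]{Jaikin}}]\label{thm:jaikin}
Let $K<F$ be finitely generated, and suppose that $\rk L>\rk K$ for every subgroup $L<F$ properly containing $K$. Then the kernel of the augmentation $\Q[F/K]\to\Q$ embeds, as a $\Q[F]$-module, in a $\mathbb D_\Q$-vector space.
\end{thm}

\begin{proof}[Proof of Proposition~\ref{prop:flex}]
1. Put $F=P*\langle\theta\rangle$, $K=A*\theta^{-1}B\theta$ and $n=\rk A$. We check the hypothesis of Theorem~\ref{thm:jaikin}. Let $L\supset K$ have rank $\le2n$. Regard $F$ as an HNN extension of $P$ over the trivial group. In its Bass--Serre tree consider the adjacent vertices $v=P$ and $v'=\theta^{-1}P$. Their stabilizers in $L$ satisfy $L_v\supset A$ and $L_{v'}\supset\theta^{-1}B\theta$.

If $v$ and $v'$ lie in the same $L$-orbit, then $L_v$ contains $A$ and a $P$-conjugate of $B$, and $L$ has a free factor $L_v*\Z$. So $\rk L\ge2n+1$ by sparseness, which is impossible. Hence the orbits are distinct and $L_v*L_{v'}$ is a free factor of $L$. Since $A$ and $B$ are free factors of $P$, so is $K$ of $L$. Thus $L=K$.

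\medskip
2. Let $I$ be the kernel of $\Q[F/K]\to\Q$. It is finitely generated, so it embeds in $\Q((F))^j$ for some $j$. We now twist the coefficients, in the manner of \cite{KS}. Let $V=\g^*$, with $P$ acting by the coadjoint action through $\rho$ and $\theta$ acting trivially. Then $V\otimes_\Q I$, with the diagonal action, is a finitely generated $\C[F]$-module. It embeds in $V((F))^j$, where $V((F))$ is the space of $V$-valued series with well-ordered support. The formula
$$
\Bigl(\sum_g c_g\,g\Bigr)\Bigl(\sum_h v_h\,h\Bigr)=\sum_{g,h}c_g\,(g\cdot v_h)\,gh
$$
extends the diagonal action to a $\C((F))$-module structure. So $V((F))^j$ is a $\mathbb D_\C$-vector space, and $V\otimes_\Q I$ embeds in some $\ell^2(F)^k$.

The coefficients of this embedding are linear functionals $o$ on $V\otimes_\Q I$. They separate points and satisfy $\sum_{g\in F}|\langle o,g\cdot e\rangle|^2<\infty$ for every $e$. A linear functional on $V\otimes_\Q I$ is a function $F/K\to\g$ modulo constants. We restrict it along the $P$-equivariant injection
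$$
\cW\to F/K,\qquad pA\mapsto pK,\quad ptA\mapsto p\theta K .
$$
Taking $e=v\otimes(u-u')$ for walls $u,u'$ containing $1$ shows that the restrictions lie in $\cH$. These elements $e$ span the dual of $\g^R/\g$. Since the functionals separate points, their images span $\g^R/\g$.
\end{proof}

\section{Proof of the perturbation theorem}\label{sec:main}

We first discretize the action of the edge group $A$. Extending the discretization to $P$ is then a finite linear problem. Proposition~\ref{prop:flex} supplies an approximate solution, and the main task is to show that an exact one exists.

\subsection{The gluing equations}

Let $\cQ$ be a partition and $\eta>0$. Choose a partition $\cP$ such that each $\cP\rho(r)$, $r\in R$, refines $\cQ$ and has cells of diameter $\le\eta$. We call any $(\cP,W)$-discretization $Z$ of $\rho|_A$ {\em $(\cQ,\eta)$-fine}. With the notation \eqref{eq:rw}, define the {\em transition maps}
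$$
T_{r,a}:M\to M,\qquad T_{r,a}(y)=\bigl((y\rho(r)^{-1})*w\bigr)\rho(r').
$$
They preserve $\nu$, satisfy $T_{r',a^{-1}}=T_{r,a}^{-1}$, and take $M_z\rho(r)$ to $M_{zw}\rho(r')$. By \eqref{eq:samecell},
\begin{equation}\label{eq:T}
T_{r,a}(y)\ \text{ and }\ y\rho(a)\ \text{ are $\eta$-close and lie in the same cell of $\cQ$.}
\end{equation}
Let $T_a:M^{R_a}\to M^{R_{a^{-1}}}$ be their product.

\begin{prop}[Gluing equations]\label{prop:glue}
For every $\eps>0$ there are $\cQ$ and $\eta\le\eps$ with the following property. For every $(\cQ,\eta)$-fine $Z$ there is a probability measure $\mu$ on $Z^R$ such that:

(a) For $(z_r)$ in the support of $\mu$, the set $\prod_r M_{z_r}\rho(r)$ contains a tuple of diameter $\le\eps$.

(b) Each coordinate $z_r$ has the law $z\mapsto\nu(M_z)$.

(c) For each $a\in\Sigma$, the tuples $(z_r\,w(r,a))_{r\in R_a}$ and $(z_{r'})_{r\in R_a}$ have the same law.
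\end{prop}

The proof occupies Sections~\ref{sec:dual}--\ref{sec:test}.

\subsection{The dual problem}\label{sec:dual}

The measures satisfying (a) form a simplex, and (b), (c) are affine conditions. Suppose that there is no solution for some $Z$. Then a linear combination of these conditions is positive on the simplex. We read it as a function on $M^R$, assigning to $y_r\in M_z\rho(r)$ the label $z$. This gives bounded functions $f_a:M^{R_a}\to\R$ and $b_r:M\to\R$ with
$$
f_{a^{-1}}\circ T_a=-f_a,\qquad \int b_r\,d\nu=0,
$$
such that
\begin{equation}\label{eq:F}
F(y):=\sum_{a\in\Sigma}f_a(y|_{R_a})+\sum_{r\in R}b_r(y_r)>0
\quad\text{for all $y\in M^R$ of diameter $\le\eps$.}
\end{equation}
We call such a system of functions an {\em obstruction}. We will bound its oscillation in terms of the average of $F$ at a small scale $s$, and then show that this average cannot be positive.

For a function $\varphi$ on $M^n$, let $\langle\varphi\rangle_s$ be the average of $|\varphi|$ over the tuples of diameter $\le s$. For an index $i$ write $y=(y_i,y_*)$, and define the {\em mixed difference}, a function on $M^{2n}$, by
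$$
\Box_i\varphi(y,y')=\varphi(y_i,y_*)-\varphi(y'_i,y_*)-\varphi(y_i,y'_*)+\varphi(y'_i,y'_*).
$$
It vanishes if $\varphi$ depends on at most one coordinate. Put
$$
\cN(s)=\langle F\rangle_s,\qquad \cD(s)=\sum_{a\in\Sigma}\sum_{i\in R_a}\langle\Box_if_a\rangle_s .
$$

\medskip
{\bf Convention.} Constants implied by $\lesssim$ may depend on $\De,R,\rho,M,\eps$ and on a parameter $\la\ge1$, when one is present. They do {\em not} depend on $s,\cQ,\eta,Z$ or the obstruction. Estimates are asserted when $s$ and $\eta/s$ are sufficiently small in terms of the former data.

\medskip
The set of $n$-tuples of diameter $\le s$ has measure comparable to $s^{(n-1)D}$. Call a random $n$-tuple {\em $s$-spread} if it has diameter $\le s$ and density $\lesssim s^{-(n-1)D}$. For such a tuple $y$,
\begin{equation}\label{eq:spread}
\E|\varphi(y)|\lesssim\langle\varphi\rangle_s .
\end{equation}
The density bound holds for tuples $(xg_ih_i)_i$, where $x$ is a random point, the $g_i$ are fixed, and the $h_i$ are independent with densities $\lesssim s^{-D}$ supported in a ball of radius $\lesssim s$. It persists under passing to subtuples and under applying measure preserving bijections to the coordinates.

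We will sum $F$ over finite subtrees $S\ni1$ of the Cayley tree. Let $\cW_S$ be the set of walls meeting $S$, and let $y\in M^{\cW_S}$. If $p$ is the vertex of $u\in\cW_S$ nearest to $1$, put $y_u(p)=y_u\rho(p)$. Define $y_u(\cdot)$ on the rest of $u\cap S$ by applying the transition maps. Then $y_u\mapsto y_u(p)$ is a measure preserving bijection, and $y_u(p)$ is within $C_S\eta$ of $y_u\rho(p)$. Indexing the walls through $p$ by $R$, we obtain tuples $y(p)\in M^R$. In the sum
$$
\Phi_S(y)=\sum_{p\in S}F(y(p)),
$$
the two terms belonging to an edge of $S$ cancel. Hence there are functions $H_u$ with
\begin{equation}\label{eq:stokes}
\Phi_S(y)=\sum_{p\in S,\ pa\notin S}f_a\bigl(y(p)|_{R_a}\bigr)+\sum_{u\in\cW_S}H_u(y_u).
\end{equation}

\subsection{A Harnack inequality}

The first estimate uses only that the overlaps of walls are bounded.

\begin{lem}[Mixed differences]\label{lem:mixed}
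There is a constant $C_0\ge1$ such that $\cD(s)\lesssim\cN(C_0s)$.
\end{lem}

\begin{proof}
Fix $a$ and $i\in R_a$. Let $S$ consist of the vertices within distance $|R|^2$ of $1$ whose reduced words do not begin with $a$. By Lemma~\ref{lem:overlap}, every edge leaving $S$, other than $[1,a]$, lies in at most one of the walls through $[1,a]$.

Let $(y,y')$ be uniformly distributed among the pairs of $R_a$-tuples of total diameter $\le s$. Give the remaining walls of $\cW_S$ independent uniform coordinates in the $s$-ball about $y_1$, and use these in all four terms of the mixed difference. By \eqref{eq:stokes}, $\Box_if_a=\Box_i\Phi_S$. The right side is a signed sum of $4|S|$ values of $F$ at tuples which are $C_0s$-spread for a suitable $C_0$. Now apply \eqref{eq:spread}.
\end{proof}

The next estimate uses the positivity of $F$ and the decay of displacements.

\begin{lem}[Harnack inequality]\label{lem:harnack}
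For every $\la\ge1$ we have $\cN(\la s)\lesssim\cN(s)$. Consequently, also $\cD(\la s)\lesssim\cN(s)$.
\end{lem}

\begin{proof}
1. By Proposition~\ref{prop:flex}, each $o\in\g^R$ extends, linearly in $o$, to a square-summable displacement, again denoted $o$. We consider those with all $|o_r|\le2(\la+2)s$. Put $\de=1/(6C_0)$. There is a ball $S$ about $1$ in the tree, independent of $s$ and $o$, such that
$$
\bigl|\Ad\rho(p)^{-1}\bigl(o(u)-o(u')\bigr)\bigr|\le\de s
$$
whenever $p$ lies on the boundary sphere of $S$ and $u,u'\ni p$. Choose $\kappa\in(0,1)$ so small that
\begin{equation}\label{eq:kappa}
d(y_u,x)\le2\kappa s\ \Longrightarrow\ d\bigl(y_u(p),x\rho(p)\bigr)\le\de s
\qquad(x\in M,\ p\in u\cap S).
\end{equation}
Then choose an integer $n$, independent of $s$ and $o$, with $|o(u)|\le n\kappa s$ on $\cW_S$.

Let $x$ be a random point. For $0\le j\le n$ and $u\in\cW_S$ put
$$
x^j_u=x\exp\bigl(\tfrac jn\,o(u)\bigr),\qquad y^j_u=x^j_uh^j_u,
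$$
where the $h^j_u$ are independent and uniform in $B(\kappa s)$. For small $s$, a boundary vertex $p$ and walls $u,u'\ni p$, we have
\begin{equation}\label{eq:bdry}
d\bigl(x^j_u\rho(p),x^j_{u'}\rho(p)\bigr)\le2\de s .
\end{equation}
By \eqref{eq:kappa}, the tuples $y^0(p)$ are $s$-spread. So $\E\,\Phi_S(y^0)\lesssim\cN(s)$.

\medskip
2. We pass from $y^j$ to $y^{j+1}$ by changing one wall at a time. Let $y,y'$ be the configurations before and after changing the wall $u$. Form $\tilde y,\tilde y'$ from $y,y'$ by keeping the $u$-coordinates and replacing all the others by new independent uniform points of $x^j_uB(\kappa s)$, the same for both. By \eqref{eq:kappa}, all tuples $\tilde y(p)$ and $\tilde y'(p)$ are $s$-spread. Hence
$$
\E\,\Phi_S(\tilde y)+\E\,\Phi_S(\tilde y')\lesssim\cN(s).
$$
Now expand
$$
\Phi_S(y')-\Phi_S(y)-\Phi_S(\tilde y')+\Phi_S(\tilde y)
$$
using \eqref{eq:stokes}. The functions $H_{u'}$ cancel, and so do the terms of the edges which do not lie in $u$. Each remaining edge contributes one mixed difference of some $f_a$. By \eqref{eq:kappa} and \eqref{eq:bdry}, its argument is $6\de s$-spread. Lemma~\ref{lem:mixed} gives
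$$
\E\,|\Phi_S(y')-\Phi_S(y)|\lesssim\cN(s)+\cD(s/C_0)\lesssim\cN(s).
$$

\medskip
3. After $n|\cW_S|$ steps we obtain $\E\,\Phi_S(y^n)\lesssim\cN(s)$. The tuples $y^n(p)$ have diameter $\lesssim s$, so all summands of $\Phi_S(y^n)$ are positive by \eqref{eq:F}. Keeping only the one for $p=1$, we get
$$
\E\,F\bigl((x\exp(o_r)h_r)_{r\in R}\bigr)\lesssim\cN(s),
$$
with $h_r$ independent and uniform in $B(\kappa s)$. Finally, let the elements $\exp(o_r)$ be independent and uniform in $B((\la+2)s)$. The resulting tuple has density $\gtrsim s^{-(|R|-1)D}$ on the tuples of diameter $\le\la s$. Hence $\cN(\la s)\lesssim\cN(s)$. The second assertion follows from Lemma~\ref{lem:mixed}.
\end{proof}

\subsection{Approximate additivity}

We draw two conclusions from the bound on mixed differences. The first will absorb the error caused by the noncommutativity of $G$, and the second the error caused by the discretization. Fix $a\in\Sigma$, and put $f=f_a$ and
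$$
\bar f(g)=\int_M f\bigl((xg_r)_r\bigr)\,d\nu(x),\qquad g\in G^{R_a}.
$$
This function is invariant under multiplying all coordinates from the left by the same element.

\begin{lem}[Averages are almost affine]\label{lem:affine}
For every $\la\ge1$ there is a real affine function $L$ on $\{\xi\in\g^{R_a}:\xi_1=0\}$ such that the average of $|\bar f(\exp\xi)-L(\xi)|$ over the ball $|\xi|\le\la s$ is $\lesssim\cN(s)$.
\end{lem}

\begin{proof}
Let $\beta$ be a smooth probability density on $B(s)$ with $\beta\lesssim s^{-D}$ and first derivatives $\lesssim s^{-D-1}$. Put $\tilde f(g)=\E\,\bar f((g_rh_r)_r)$, where the $h_r$ are independent with density $\beta$.

We first compare $\tilde f$ with $\bar f$. Insert the factors $h_r$ one at a time. In the increment caused by inserting $h_i$, replace all coordinates with $r\ne i$ by $g_ih'_r$, where the $h'_r$ are new independent variables with density $\beta$. This changes the increment by a mixed difference of $\bar f$. By left invariance, the expectation of the new increment does not depend on $g$. So \eqref{eq:spread} and Lemma~\ref{lem:harnack} give a constant $c$ such that $|\tilde f(\exp\xi)-\bar f(\exp\xi)-c|$ has average $\lesssim\cN(s)$.

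For $X\in\g$, let $X^{(i)}$ denote the right-invariant vector field in the coordinate $i$. If $i\ne j$, then $X^{(i)}Y^{(j)}\tilde f(g)$ is the integral of $\bar f(g')$ against a product kernel whose $i$-th and $j$-th factors have integral zero. Such a kernel annihilates functions independent of $g'_i$ and functions independent of $g'_j$. So we may replace $\bar f(g')$ by $\Box_i\bar f(g',g'')$ and average over $g''\in B(s)^{R_a}$. For $g\in B(\la s)^{R_a}$ this gives
$$
|X^{(i)}Y^{(j)}\tilde f(g)|\lesssim|X|\,|Y|\,s^{-2}\cN(s).
$$
By left invariance, $\sum_jY^{(j)}\tilde f=0$. So the same bound holds for $i=j$. The curve $\tau\mapsto\exp(\tau\xi)$ is an integral curve of $\sum_i\xi_i^{(i)}$. Taylor's formula along it shows that
$$
|\tilde f(\exp\xi)-\tilde f(1)-d\tilde f_1(\xi)|\lesssim\cN(s).\qedhere
$$
\end{proof}

A {\em box} in $M^{R_a}$ is a product of cells of $\cQ$.

\begin{lem}[Additivity on boxes]\label{lem:boxes}
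Suppose that the cells of $\cQ$ have diameter $\le s$. Let $U$ be the union of the boxes which contain a tuple of diameter $\le\la s$. Then on $U$ we have
$$
f(y)=f^0(y)+\sum_{i\in R_a}e_i(y_i)+f^1(y),\qquad \int_U|f^1|\le C\,\cN(s),
$$
where $f^0$ is constant on boxes and the $e_i$ are bounded functions on $M$. The constant $C$ may depend on $s$ and $\cQ$, but not on $\eta$, $Z$ or the obstruction.
\end{lem}

\begin{proof}
Let $y'$ be uniform in the box of $y$, and put $f^0(y)=\E f(y')$. Write $f(y)-f(y')$ as a sum of increments, changing one coordinate at a time. Up to a mixed difference, the $i$-th increment equals $f(y_i,y''_*)-f(y'_i,y''_*)$, where the coordinates of $y''_*$ are independent and uniform in the cell of $y_i$. Given $y$, the expectation of this expression is a function $e_i(y_i)$ of $y_i$ alone.

For $y$ uniform in $U$, the arguments of the mixed differences have diameter $\le(\la+2)s$, and their densities are bounded in terms of $\cQ$. The claim follows from Lemma~\ref{lem:harnack}.
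\end{proof}

\subsection{A test measure}\label{sec:test}

\begin{proof}[Proof of Proposition~\ref{prop:glue}]
1. By Proposition~\ref{prop:flex}, the spaces $E=\g^R/\g$ and $E_a=\g^{R_a}/\g$ are quotients of $\cH$. We give them the quotient Hermitian norms, and represent their elements by tuples with $o_1=0$. Since $a$ acts unitarily on $\cH$, the map
\begin{equation}\label{eq:isom}
E_{a^{-1}}\to E_a,\qquad o\mapsto\bigl(\Ad\rho(a)(o_{r'}-o_{1'})\bigr)_{r\in R_a},
\end{equation}
is an isometry. Here $r\mapsto r'$ is the bijection \eqref{eq:rw}.

Embed $E$ isometrically in $\C^k$ with $k>\dim_\C E$. Let $o\in E$ be the orthogonal projection of a uniform point of the unit ball. The image of $o$ in any Hermitian quotient $E'$ of $E$ has a continuous density proportional to $(1-|\cdot|^2)_+^{k-\dim_\C E'}$. In particular, \eqref{eq:isom} matches the laws of the images of $o$.

Let $x$ be an independent random point, and let $\pi$ be the law of $(x\exp(so_r))_{r\in R}$. For some fixed $c>0$, its density is $\gtrsim s^{-(|R|-1)D}$ on the tuples of diameter $\le cs$. So, for any obstruction, Lemma~\ref{lem:harnack} gives
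\begin{equation}\label{eq:lower}
\int F\,d\pi\ge c_0\,\cN(s)>0
\end{equation}
with a fixed constant $c_0>0$.

Let $\pi_a$ be the marginal of $\pi$ on $M^{R_a}$. Let $\pi'_a$ be the image of $\pi_{a^{-1}}$ under $y\mapsto(y_{r'}\rho(a)^{-1})_{r\in R_a}$, and let $\pi''_a$ be its image under $T_{a^{-1}}$. Every coordinate of $\pi$ has law $\nu$, so the functions $b_r$ integrate to zero. Therefore
\begin{equation}\label{eq:defect}
2\int F\,d\pi=\sum_{a\in\Sigma}\int f_a\,d(\pi_a-\pi'_a)+\sum_{a\in\Sigma}\int f_a\,d(\pi'_a-\pi''_a).
\end{equation}

\medskip
2. The measures $\pi_a$ and $\pi'_a$ are the laws of $x\exp\xi$ and $x\exp\xi'$, where
$$
\xi_r=so_r,\qquad \xi'_r=\Ad\rho(a)\log\bigl(\exp(-so_{1'})\exp(so_{r'})\bigr)\qquad(r\in R_a).
$$
Both tuples have vanishing coordinate at the index $1$, and norm $\le\la s$ for a fixed $\la$. As $s\to0$, the map $o\mapsto\xi'/s$ converges in $C^1$ on compact sets to the linear surjection $E\to E_a$ given by \eqref{eq:isom}. Hence $\xi'/s$ has a continuous density, which converges uniformly to that of $\xi/s$.

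Since $G$ is complex, $\xi$ and $\xi'$ are holomorphic functions of $o$. They vanish at $o=0$, and the law of $o$ is invariant under multiplication by unit complex numbers. By the mean value property,
\begin{equation}\label{eq:mean}
\E\,\xi=\E\,\xi'=0 .
\end{equation}
Thus the affine function $L$ of Lemma~\ref{lem:affine} has the same expectation at $\xi$ and $\xi'$. That lemma now yields
$$
\Bigl|\int f_a\,d(\pi_a-\pi'_a)\Bigr|=\bigl|\E\,\bar f(\exp\xi)-\E\,\bar f(\exp\xi')\bigr|\le\vartheta(s)\,\cN(s),
$$
where $\vartheta(s)\to0$ as $s\to0$, independently of the obstruction. We fix $s$ so small that all previous estimates apply and $|\Sigma|\,\vartheta(s)<c_0$. We also fix a partition $\cQ$ with cells of diameter $\le s$.

\medskip
3. By \eqref{eq:T}, $\pi''_a$ is the image of $\pi'_a$ under a product of measure preserving bijections which preserve the cells of $\cQ$ and move points by at most $\eta$. So $\pi'_a-\pi''_a$ gives zero mass to every box, and its marginal in each coordinate vanishes. It is supported in the set $U$ of Lemma~\ref{lem:boxes} for the parameter $2\la$. Its density is bounded by a quantity $\vartheta'(\eta)$ tending to $0$ with $\eta$, because $\pi'_a$ has a fixed continuous density. Only the term $f^1$ of that lemma contributes, and
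$$
\Bigl|\int f_a\,d(\pi'_a-\pi''_a)\Bigr|\le C\,\vartheta'(\eta)\,\cN(s).
$$
For small $\eta$, the right side of \eqref{eq:defect} is therefore less than $2c_0\,\cN(s)$. This contradicts \eqref{eq:lower}. Hence no $(\cQ,\eta)$-fine discretization has an obstruction.
\end{proof}

\subsection{Assembling the finite action}\label{sec:assemble}

\begin{proof}[Proof of Theorem~\ref{thm:approx}]
1. Take $Z$ and $\mu$ as in Proposition~\ref{prop:glue}. Condition (c), and the equality of the laws of $z_1$ and $z_{t^{-1}}$, are homogeneous linear equations with integer coefficients. So they have a nonnegative integer solution with the same support as $\mu$. We regard it as a finite set $\Omega_1$ with maps $z_r:\Omega_1\to Z$. By (b), these maps are onto.

By (c), each basis element $a$ of $P$ can be made to permute $\Omega_1$ so that
\begin{equation}\label{eq:equiv}
z_{r'}(\omega a)=z_r(\omega)\,w(r,a)\qquad(r\in R_a).
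\end{equation}
This defines an action of the free group $P$, and \eqref{eq:equiv} holds for all $a\in\Sigma$. Put $z=z_1$ and $z'=z_{t^{-1}}$. Applying \eqref{eq:equiv} along loops in the two Schreier subgraphs gives
$$
z(\omega w)=z(\omega)w,\qquad z'(\omega\cdot twt^{-1})=z'(\omega)w\qquad(w\in A).
$$

\medskip
2. It remains to define the action of $t$. The pair $\{A,B\}$ is malnormal in $P$. So $\De$ is hyperbolic, and $A$ and $P$ are quasiconvex in it \cite{BF,IKapovich}. A hyperbolic group with a quasiconvex hierarchy is virtually compact special \cite{Wise}, and its quasiconvex subgroups are separable \cite{HW}. We apply this to the kernel of the action of $P$ on $\Omega_1$. It gives a finite quotient $\psi:\De\to\bar\De$ such that $P\cap\ker\psi$ acts trivially on $\Omega_1$.

Let $P$ act diagonally on $\Omega=\Omega_1\times\bar\De$, and pull the maps $z_r$ back to $\Omega$. The two actions of $A$ on $\Omega$, by $w$ and by $twt^{-1}$, both factor through free actions of the finite group $\psi(A)$. The maps $z$ and $z'$ are equivariant for these respective actions, and their fibres over each point of $Z$ have the same size. A free $\psi(A)$-set over $Z$ is determined up to isomorphism by the sizes of its fibres, because each fibre is a free set for the stabilizer of its base point. So there is a permutation $\omega\mapsto\omega t$ of $\Omega$ with
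$$
(\omega\cdot twt^{-1})\,t=(\omega t)\,w,\qquad z(\omega t)=z'(\omega).
$$
This extends the action of $P$ to $\De$.

\medskip
3. Choose a point $p_Q$ in each cell $Q$ of the partition $\cC$ which colours $Z$, and put
$$
x(\omega)=p_{c(z(\omega))}.
$$
The image of $x$ is $\eta$-dense. By (a), each set $M_{z_r(\omega)}\rho(r)$ lies within $3\eps$ of $x(\omega)$. For $r=t^{-1}$ this shows that $x(\omega t)$ is $O(\eps)$-close to $x(\omega)\rho(t)$. For $a\in\Sigma$, use \eqref{eq:equiv} with $r=1$. The point $x(\omega a)$ is within $3\eps$ of
$$
M_{z_{1'}(\omega a)}\rho(1')=T_{1,a}(M_{z(\omega)}),
$$
and hence, by \eqref{eq:T}, is $O(\eps)$-close to $x(\omega)\rho(a)$. The implied constants are independent of $\eps$. So $(\Omega,x)$ is an $O(\eps)$-model.
\end{proof}

Together with Proposition~\ref{prop:sparse} and Lemma~\ref{lem:cocycle}, this proves Theorem~\ref{thm:main}.

\section{Applications to subgroups of lattices}\label{sec:appl}

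In this section $G$ is a connected complex simple Lie group, and $X$ is its symmetric space with a base point $x_0$.

\subsection{Perturbations of Anosov representations}

The index of $\La'$ in Theorem~\ref{thm:main} is not bounded as $\eps\to0$, so openness of the Anosov condition for a fixed group is not enough. We use two results of Kapovich, Leeb and Porti. First, a representation of a hyperbolic group is Anosov if and only if its orbit map sends geodesics to uniform Morse quasigeodesics of the corresponding type \cite{KLP1}. Second, for given Morse constants there is a scale $\ell$ with the following property: a path whose subpaths of length $\ell$ are Morse with these constants is a Morse quasigeodesic of the same type, with uniform constants \cite[Theorem 1.1]{KLP2}.

\begin{lem}[Perturbations are Anosov]\label{lem:anosov}
Let $\rho:\La\to G$ be Anosov. If $\eps$ is small and an $\eps$-perturbation $f$ of $\rho$ restricts to a homomorphism on a finite index subgroup $\La'$, then $f|_{\La'}$ is Anosov of the same type. In particular, it has finite kernel.
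\end{lem}

\begin{proof}
Paths within distance $1$ of the $\rho$-orbit images of geodesics are uniformly Morse. Let $\ell$ be the scale for their constants. For small $\eps$, the point $f(\la\la')x_0$ is within distance $1$ of $f(\la)\rho(\la')x_0$ for all $\la$ and all $\la'$ of length $\le\ell+2$. So $\la\mapsto f(\la)x_0$ sends geodesics to paths which are locally, and hence globally, uniformly Morse. The same is true on $\La'$, whose geodesics stay uniformly close to geodesics of $\La$.
\end{proof}

\begin{rem}\label{rem:mostow}
Let $\La$ and $\Ga$ be uniform lattices in $PSL(2,\C)$ which are not commensurable, even after conjugation. By Lemma~\ref{lem:anosov} and Mostow rigidity, the conclusion of Theorem~\ref{thm:main} fails for the inclusion of $\La$. The group $\La$ is hyperbolic and cubulated, but not locally quasiconvex.
\end{rem}

\subsection{Zariski density}

Proposition~\ref{prop:glue} holds for every sufficiently fine discretization. We use this freedom to make the image Zariski dense.

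Let $a,b$ be two basis elements of $A$ such that $\rho(a)$ and $\rho(b)$ generate unbounded cyclic groups. Let $\cC$ be a partition with small cells and base points $p_Q\in Q$. The {\em holonomy} of an $a$-edge from colour $Q$ to colour $Q'$ is the unique element near $\rho(a)$ which takes $p_Q$ to $p_{Q'}$, and likewise for $b$. Holonomies are multiplied along paths.

\begin{lem}[Dense holonomy]\label{lem:dense}
There is a connected $\cC$-graph $Y$, with labels $a$ and $b$ only, whose fundamental group has Zariski dense holonomy.
\end{lem}

\begin{proof}
We use the theorems of Moore, Howe--Moore and Borel, see \cite{Zimmer}. Both $\rho(a)$ and $\rho(b)$ act ergodically on $M$. So any colour can be joined to any other by a directed $a$-path, and also by a directed $b$-path. Fix a colour $Q_0$. After conjugating $\Ga$, we may assume that $p_{Q_0}$ is the trivial coset.

1. Let $\Ga_1<\Ga$ be generated by the holonomies of the directed $a$-paths from $Q_0$ to $Q_0$. Write $Q=p_QU_Q$ with $U_Q\subset G$ near $1$, and let $g_Q$ be the holonomy of a directed $a$-path from $Q_0$ to $Q$. Appending a return path shows that the coset $\Ga_1g_Q$ does not depend on the path. Hence the set $\bigcup_Q\Ga_1g_QU_Q\subset\Ga_1\backslash G$ is $\rho(a)$-invariant. It has finite positive measure. By the Howe--Moore theorem, $L^2(\Ga_1\backslash G)$ contains a nonzero $G$-invariant vector. So $\Ga_1$ is a lattice, and it is Zariski dense.

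One of the above holonomies has infinite order. Otherwise, being closed under products, they would form a group, and the lattice $\Ga_1$ would be torsion.

2. Consider the connected $\cC$-graphs with labels $a,b$ in which some vertex lacks an incoming or outgoing edge with one of these labels. Choose one, $Y$, for which the Zariski closure of the holonomy has maximal dimension. By step 1, this dimension is positive. Starting with a missing edge and continuing along $b$-edges, attach a path which ends with a $b$-edge at a new vertex $v$ of colour $Q_0$. Let $H$ be the identity component of the Zariski closure of the holonomy based at $v$.

We can attach at $v$ any one directed $a$-cycle based at the colour $Q_0$, and the vertex $v$ still lacks a $b$-edge. By maximality, the identity component remains $H$. So the holonomy of the cycle normalizes $H$. Thus $\Ga_1$, and hence $G$, normalizes $H$. Since $G$ is simple, $H=G$.
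\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:thin}]
Take $\La_1<\De$ as in Proposition~\ref{prop:sparse}, with basis elements $a,b$ of $A$ lying in $\La_1$. Extend the Anosov representation $\rho|_{\La_1}$ to $\De$ by the retraction. The elements $\rho(a)$ and $\rho(b)$ generate unbounded cyclic groups. By Lemma~\ref{lem:complete}, we can carry out Section~\ref{sec:assemble} with a discretization $Z$ containing the graph $Y$ of Lemma~\ref{lem:dense}.

Choose $\omega_0\in\Omega$ such that $z(\omega_0)$ is a vertex of $Y$, and let $\La'$ be its stabilizer in $\La_1$. By Lemma~\ref{lem:cocycle}, $\al(\omega_0,\cdot)$ is a homomorphism from $\La'$ to a conjugate of $\Ga$. For small $\eps$ it is Anosov by Lemma~\ref{lem:anosov}, and it is injective because $\La_1$ is torsion-free.

The group $\La'$ contains a finite index subgroup of $\pi_1(Y,z(\omega_0))<\langle a,b\rangle$. On this subgroup $\al(\omega_0,\cdot)$ is the holonomy of $Y$. So the image is Zariski dense. It has infinite index because $\La'$ has cohomological dimension $\le2$, while $\dim X\ge3$.
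\end{proof}

\subsection{Examples}

\begin{proof}[Proof of Corollary~\ref{cor:carpet}]
Let $\La$ be the fundamental group of a compact orientable hyperbolic $3$-manifold with nonempty totally geodesic boundary. Its boundary at infinity is a Sierpi\'nski carpet. It is cubulated \cite{Wise}. It is locally quasiconvex by Thurston's theorem that finitely generated subgroups of geometrically finite Kleinian groups of infinite covolume are geometrically finite \cite{Morgan}. After passing to finite index, it is a convex cocompact subgroup of $SL(2,\C)$. Composing with the principal homomorphism $SL(2,\C)\to G$ gives a Borel Anosov representation \cite{GW}. Now apply Theorem~\ref{thm:thin}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:univ}]
Every cubulated hyperbolic group virtually has a projective Anosov representation in some $SL(k,\R)$, by \cite{DFWZ}. Its direct sum with a trivial representation is projective Anosov in $SL(n,\C)$ for every $n\ge k$. Theorem~\ref{thm:thin} applies.
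\end{proof}

\end{document}
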